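# A proof of the Johansson–Kahn–Vu conjecture on factors in random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed graph or uniform hypergraph $F$, we determine the threshold for an $F$-factor in the binomial random graph or hypergraph. This proves a 2008 conjecture of Johansson, Kahn and Vu. More generally, we determine, up to a constant factor, the density needed to tile all but $n\exp(-t)$ vertices, for all $1\le t\le\log n$. The proof uses a rooted version of the onion decomposition that Lee, Pernice, Rajaraman and Zadik introduced for planted subgraph recovery.

## 1. Introduction

Fix $r\ge2$ and an $r$-uniform hypergraph $F$ with at least one edge. Let $V$ be its vertex set and $v=|V|$. Let $G^r(n,p)$ be the binomial random $r$-uniform hypergraph on $[n]$. We always assume $v\mid n$. An *$F$-tiling* is a collection of vertex-disjoint copies of $F$. An *$F$-factor* is an $F$-tiling that covers every vertex.

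For nonempty $U\subseteq V$, let $e(U)$ be the number of edges of $F$ inside $U$. Put
$$d=\max_{|U|\ge2}\frac{e(U)}{|U|-1},\qquad \alpha=\frac1d,\qquad f(U)=|U|-1-\alpha e(U)\ge0 .$$
Call $U$ *tight* if $f(U)=0$. Singletons are tight. Define
$$s_y=\min\{e(U):\ y\in U,\ |U|\ge2,\ U\text{ tight}\},\qquad s=\max_{y\in V}s_y,$$
where $\min\emptyset=\infty$ and $1/\infty=0$. We call $F$ *vertex-balanced* if $s<\infty$, and *strictly balanced* if $V$ is the only tight set with at least two vertices.

**Conjecture** (Johansson, Kahn and Vu [JKV, Conjecture 1.1 and Lemma 1.4]). *For every $F$, the threshold for an $F$-factor is $n^{-1/d}(\log n)^{1/s}$.*

### Previous results

- Ruciński [Ru] and Alon and Yuster [AY] proved the conjecture for graphs of minimum degree less than $d$. Łuczak and Ruciński [ŁR] settled trees. Ruciński [Ru] also showed that $n^{-1/d}$ is the threshold for tiling all but a fixed proportion of the vertices.
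- Johansson, Kahn and Vu [JKV] proved the conjecture for strictly balanced $F$, and the upper bound $n^{-1/d+o(1)}$ for all $F$. In the strictly balanced case even the sharp threshold is now known, through work of Kahn [K], Riordan [Ri], Heckel [H], and Burghart, Heckel, Kaufmann, Müller and Pasch [BHKMP].
- Gerke and McDowell [GM] proved the conjecture for graphs that are not vertex-balanced. Their method also covers some vertex-balanced graphs; see the survey [B].
- Riordan [Ri] came within a polylogarithmic factor when $V$ is tight. The theorem of Frankston, Kahn, Narayanan and Park [FKNP] gives the upper bound $O(n^{-1/d}\log n)$ for all $F$.

The general vertex-balanced case has remained open; see [CHMS] for a recent account. The Park–Pham theorem [PP] and the recent proof of the second Kahn–Kalai conjecture [O] do not decide it, since both lose a full factor $\log n$.

### New results

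We write "whp" for "with probability tending to 1 as $n\to\infty$". Logarithms are natural.

**Theorem 1.** *For every $F$ there are constants $0<c<C$ such that the following holds for every $t=t(n)\in[1,\log n]$.*

*(a) If $p\ge Cn^{-1/d}t^{1/s}$, then whp $G^r(n,p)$ has an $F$-tiling that leaves at most $n\exp(-t)$ vertices uncovered.*

*(b) If $p\le cn^{-1/d}t^{1/s}$, then whp it has no such tiling.*

The number of uncovered vertices is a multiple of $v\ge2$. Taking $t=\log n$ therefore gives the conjecture.

**Corollary 2.** *For every fixed graph or uniform hypergraph $F$ with at least one edge, the threshold for an $F$-factor is $n^{-1/d}(\log n)^{1/s}$.*

For example, the 5-cycle with one chord is vertex-balanced but not strictly balanced, and its threshold is $n^{-2/3}(\log n)^{1/6}$.

Theorem 1 also describes the range below the threshold. If $s<\infty$ and $p=\lambda n^{-1/d}$ with $C\le\lambda\le c(\log n)^{1/s}$, then whp a largest $F$-tiling misses $n\exp(-\Theta(\lambda^s))$ vertices. We do not address the sharp constant or the hitting time.

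### Method

Lee, Pernice, Rajaraman and Zadik [LPRZ] peel an arbitrary graph into layers, each balanced relative to the earlier ones. They then condition on the inner part and apply the planting trick to the rest. We adapt this scheme to factors.

We choose a root $x$ with $s_x=s$ and split $F-x$ into its maximal tight sets, called blocks. (Contracting dense pieces is also the starting point of [GM].) The blocks occupy only $n-n/v$ vertices of a factor, so they can be packed greedily. We condition on a large pool of copies of each block. The planting trick then shows that $O(t)$ random candidate copies of $F$ per vertex, assembled from the pools, contain the desired tiling. Finally, we place the remaining edges of these candidates inside the random hypergraph, one onion layer at a time. For this we prove a weighted form of Riordan's coupling [Ri].

### Standard tools

For a finite set $X$, let $X_p$ contain each element independently with probability $p$. We use Harris's inequality and the following facts (see [JLR] for the probabilistic ones).

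- *The BK inequality.* Two increasing events occur disjointly with probability at most the product of their probabilities.
- *Janson's inequality.* Let $Z$ count the indices $i$ with $A_i\subseteq X_p$. Let $\Delta=\sum p^{|A_i\cup A_j|}$, summed over ordered pairs with $A_i\cap A_j\ne\emptyset$, including $i=j$. Then $\mathbb P(Z\le\mathbb EZ/2)\le\exp(-(\mathbb EZ)^2/(8\Delta))$.
- *The Erdős–Rado sunflower lemma.* Among more than $\ell!\,k^\ell$ distinct $\ell$-sets, there are $k$ whose pairwise intersections all equal one set, the *kernel*.

Throughout, $n$ is sufficiently large.

## 2. A rooted onion decomposition

The function $e$ is supermodular. So whenever $U\cap U'\neq\emptyset$,
$$f(U\cup U')+f(U\cap U')\le f(U)+f(U').$$
Since $f\ge0$, the union and the intersection of two intersecting tight sets are tight.

Fix $x\in V$ with $s_x=s$. Let $B_1,\dots,B_k$ be the maximal tight subsets of $V\setminus\{x\}$, and let $B_0=\{x\}$. These sets, the *blocks*, partition $V$. For a nonempty subset $Y$ of a block, let $\overline Y$ be the smallest tight set containing $Y$. It lies in the same block.

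An edge is *crossing* if it is not contained in a block. If $U$ is a union of $b$ tight sets lying in distinct blocks, then
$$f(U)=b-1-\alpha\cdot\#\{\text{crossing edges inside }U\}.\tag{1}$$

Put $T_0=\{x\}$. Given $T_{j-1}\ne V$, consider all unions of blocks that strictly contain $T_{j-1}$. Let $T_j$ be an inclusion-minimal minimizer of $f$ among them. This produces a chain
$$\{x\}=T_0\subsetneq T_1\subsetneq\dots\subsetneq T_m=V,\qquad m<v.$$
We have $f(T_j)\ge f(T_{j-1})$. For $j=1$ this holds because $f(T_0)=0$. For $j>1$ it holds because $T_j$ was a candidate at the previous step.

The $j$th *layer* $E_j$ consists of the crossing edges inside $T_j$ but not inside $T_{j-1}$. It may be empty. At step $j$, blocks inside $T_{j-1}$ are *old*, and blocks inside $T_j\setminus T_{j-1}$ are *new*.

**Lemma 3.** *Let $\emptyset\ne S\subseteq E_j$. Suppose the vertex set $\bigcup S$ meets $a$ old blocks and $b$ new blocks. Let $Y_1,\dots,Y_b$ be its intersections with these new blocks.*

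*(i) If $a=0$, then $\alpha|S|<b-1$.*

*(ii) Always $\alpha|S|\le b$, and equality implies $S=E_j$.*

*(iii) If $a=1$ and $\alpha|S|=b$, then the old block is $\{x\}$, and $|S|+\sum_i e(\overline{Y_i})\ge s$. In particular $s<\infty$.*

*Proof.* Note that $b\ge1$.

(i) The edges of $S$ are crossing, so $b\ge2$. The union $U$ of the $b$ blocks avoids $x$ and strictly contains a block, so it is not tight. By (1), $0<f(U)\le b-1-\alpha|S|$.

(ii) Let $U$ be the union of $T_{j-1}$ and the $b$ new blocks. Let $S'\supseteq S$ be the set of edges of $E_j$ inside $U$. By the choice of $T_j$ and (1),
$$f(T_{j-1})\le f(T_j)\le f(U)=f(T_{j-1})+b-\alpha|S'|.$$
Hence $\alpha|S|\le b$. Equality forces $S=S'$ and $f(U)=f(T_j)$. Minimality then gives $U=T_j$, so $S=E_j$.

(iii) Let $B$ be the old block, and put $U=B\cup\overline{Y_1}\cup\dots\cup\overline{Y_b}$. By (1), $0\le f(U)\le b-\alpha|S|=0$. So $U$ is tight, and its crossing edges are exactly those of $S$. If $B\neq\{x\}$, then $U$ contradicts the maximality of $B$. Thus $B=\{x\}$, and $|S|+\sum_ie(\overline{Y_i})=e(U)\ge s_x=s$. ∎

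There are finitely many pairs $(j,S)$. Fix $\varepsilon=\varepsilon(F)>0$ such that the inequality in (i), and the inequality in (ii) whenever it is strict, hold with a gap of at least $2\varepsilon$.

## 3. The planting step

A measure $\mu$ on subsets of a finite set $\Omega$ is *$q$-spread* if $\mu(\{A:A\supseteq S\})\le q^{|S|}$ for all $S\subseteq\Omega$. In particular, its total mass is at most 1.

We need a truncated form of the spread lemma of [ALWZ, FKNP]. We include a proof, following the planting argument of Mossel, Niles-Weed, Sun and Zadik [MNSZ] that is also used in [LPRZ].

**Lemma 4.** *Let $\mu$ be a $q$-spread probability measure on sets of size at most $N$. Let $\tau\ge1$ be an integer with $17q\tau\le1$. With probability $1-o(1)$, some $A\in\operatorname{supp}\mu$ satisfies $|A\setminus\Omega_{17q\tau}|\le2^{-\tau}N$. Here $o(1)\to0$ as $N\to\infty$, uniformly in the other parameters.*

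*Proof.* We first describe one round. Let $\nu$ be a $q$-spread measure on sets of size at most $z$. Let $R\sim\Omega_\rho$ and $z'\ge0$. Call $(A,R)$ *good* if some $A'\in\operatorname{supp}\nu$ satisfies $A'\subseteq A\cup R$ and $|A'\cap A|\le z'$. Put
$$\beta=\sum_{i>z'}\binom{\lfloor z\rfloor}{i}(q/\rho)^i .$$
We claim that the bad pairs have mass at most $2\sqrt\beta$ under $\nu\otimes\mathbb P$. If $\beta=0$, take $A'=A$. Otherwise let
$$\Lambda(Y)=\sum_{A'\subseteq Y}\nu(A')\rho^{-|A'|}.$$
The pairs with $A\cup R=Y$ have mass $\Lambda(Y)\mathbb P(R=Y)$. Hence those with $\Lambda(A\cup R)\le\sqrt\beta$ have mass at most $\sqrt\beta$.

For a bad pair, only sets $A'$ with $|A'\cap A|>z'$ contribute to $\Lambda(A\cup R)$. For fixed $A$, the expected contribution of such sets is
$$\sum_{A':\,|A'\cap A|>z'}\nu(A')\rho^{-|A'\cap A|}\le\beta,$$
by spreadness. Markov's inequality now proves the claim.

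Given $R$, discard each $A$ for which $(A,R)$ is bad. Replace every other $A$ by $A'\setminus R\subseteq A\cap A'$, for a witness $A'$. The resulting measure is $q$-spread and is supported on sets of size at most $z'$. The union of any of these sets with $R$ contains a member of $\operatorname{supp}\nu$. The expected loss of mass is at most $2\sqrt\beta$.

Starting from $\mu$ and $z=N$, perform independent rounds with $\rho=16q$ and $z'=z/2$. In each round $\beta\le2^z16^{-z/2}=2^{-z}$. Stop after $\tau$ rounds, or earlier if $z<\sqrt{\log N}$. The values of $z$ used form a geometric sequence bounded below by $\sqrt{\log N}$, so the total expected loss is $o(1)$.

If we stopped early, then $\tau\ge\frac12\log N$. In that case perform one more round, with $\rho=q\tau$ and $z'=0$. Here $\beta\le(1+1/\tau)^z-1=o(1)$.

The final mass lies in $[0,1]$ and has expectation $1-o(1)$, so it is positive with probability $1-o(1)$. All sets in the final support have size at most $2^{-\tau}N$. The densities of the rounds sum to at most $17q\tau$, and the lemma follows. ∎

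## 4. A weighted coupling lemma

Testing sets one at a time, after random thinning, is Riordan's idea [Ri]. We control the error term by a sunflower argument in the style of Erdős and Tetali [ET].

**Lemma 5.** *For integers $\ell,\kappa\ge1$ and $\varepsilon>0$ there is $\gamma>0$ with the following property. Let $|X|\le n^\kappa$ and $0<p\le1/2$. Suppose $w:\binom X\ell\to[0,1]$ satisfies*
$$w(A)\le\gamma p^\ell\quad\text{for all }A,\qquad\qquad\sum_{A\supseteq S}w(A)\le n^{-\varepsilon}p^{|S|}\quad\text{whenever }0<|S|<\ell.$$
*Let $\mathcal H$ contain each $A\in\binom X\ell$ independently with probability $w(A)$. Then $\mathcal H$ can be coupled with $W\sim X_p$ so that, with probability $1-O(1/n)$, every member of $\mathcal H$ is contained in $W$. The implied constant depends only on $\ell,\kappa,\varepsilon$.*

*Proof.* Put
$$k_0=\lceil(2\kappa\ell+1)/\varepsilon\rceil+1,\qquad M=2^\ell\ell!\,k_0^\ell,\qquad\gamma=\frac1{4(M+1)}.$$
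Let $\theta_A=2w(A)/p^\ell\le2\gamma$. For $R\subseteq X$, define
$$Q_A(R)=\sum_{A'\ne A,\ A'\cap A\ne\emptyset}\theta_{A'}\,p^{|A'\setminus(A\cup R)|}.$$
This is increasing in $R$.

*Step 1: with probability $1-O(1/n)$, we have $Q_A(W)\le1/2$ for all $A$.*

Let $W'$ be an independent copy of $W$. Independently of both, let $\mathcal B$ contain each $\ell$-set $A'$ independently with probability $\theta_{A'}/(2\gamma)$. Let $Z_A$ count the sets $A'\in\mathcal B\setminus\{A\}$ with $A'\cap A\ne\emptyset$ and $A'\setminus A\subseteq W\cup W'$. Then
$$Q_A(W)=2\gamma\,\mathbb E[Z_A\mid W].$$

Let $\mathcal S$ be the following event: for some $S$ with $0<|S|<\ell$, there are $k_0$ members $A'\supseteq S$ of $\mathcal B$ whose differences $A'\setminus S$ are pairwise disjoint subsets of $W\cup W'$. A union bound gives
$$\mathbb P(\mathcal S)\le\sum_S\Big(\sum_{A'\supseteq S}\frac{w(A')}{\gamma p^\ell}(2p)^{\ell-|S|}\Big)^{k_0}\le n^{\kappa\ell}\big(2^\ell n^{-\varepsilon}/\gamma\big)^{k_0}=O(n^{-\kappa\ell-1}).$$

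Suppose $Z_A>M$. Then more than $\ell!\,k_0^\ell$ of the counted sets have the same nonempty intersection with $A$. Some $k_0$ of them form a sunflower. Its kernel contains that intersection, so $\mathcal S$ holds. Therefore $Z_A\le M+n^{\kappa\ell}\mathbf 1_{\mathcal S}$ for every $A$.

By Markov's inequality, $n^{\kappa\ell}\mathbb P(\mathcal S\mid W)\le1$ with probability $1-O(1/n)$. In that case $Q_A(W)\le2\gamma(M+1)=1/2$ for all $A$.

*Step 2: sequential testing.*

Let $\xi_A\sim\operatorname{Bernoulli}(\theta_A)$ be independent of each other and of $W$. Let $\mathcal E_A$ be the event that $\xi_A=1$ and $A\subseteq W$. Go through the sets with $w(A)>0$ in a fixed order, revealing only whether $\mathcal E_A$ holds.

When we reach $A$, let $\rho_A$ be the conditional probability of $\mathcal E_A$ given the earlier outcomes. Let $R\subseteq W$ be the union of the earlier successful sets. We claim that
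$$\rho_A\ge2w(A)\big(1-Q_A(R)\big).\tag{2}$$

Conditioning on the earlier successes fixes some variables to be 1, and so gives a product measure $\mathbb P'$. Let $\mathcal D_0$ be the event that $\mathcal E_{A'}$ fails for every earlier unsuccessful $A'$ disjoint from $A$. Define $\mathcal D_1$ likewise for the earlier unsuccessful $A'$ that meet $A$. Under $\mathbb P'$, the events $\mathcal E_A$ and $\mathcal D_0$ are independent. Hence
$$\rho_A=\mathbb P'(\mathcal E_A\mid\mathcal D_0\cap\mathcal D_1)\ge\mathbb P'(\mathcal E_A\cap\mathcal D_1\mid\mathcal D_0)=\mathbb P'(\mathcal E_A)\,\mathbb P'(\mathcal D_1\mid\mathcal E_A\cap\mathcal D_0).$$
We have $\mathbb P'(\mathcal E_A)\ge\theta_Ap^\ell=2w(A)$. Also, $\mathbb P'(\,\cdot\mid\mathcal E_A)$ is a product measure and $\mathcal D_0$ is decreasing. So for each $A'$ in the definition of $\mathcal D_1$, Harris's inequality gives
$$\mathbb P'(\mathcal E_{A'}\mid\mathcal E_A\cap\mathcal D_0)\le\mathbb P'(\mathcal E_{A'}\mid\mathcal E_A)=\theta_{A'}p^{|A'\setminus(A\cup R)|}.$$
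A union bound proves (2).

We build $\mathcal H$ during the testing, using fresh independent coins. If $\rho_A\ge w(A)$, include $A$ with probability $w(A)/\rho_A$ when $\mathcal E_A$ holds, and omit it when $\mathcal E_A$ fails. If $\rho_A<w(A)$, include $A$ with probability $w(A)$ regardless of $\mathcal E_A$.

Given all earlier outcomes and coins, $A$ is included with probability exactly $w(A)$. So $\mathcal H$ has the required law. On the event of Step 1, (2) gives $\rho_A\ge w(A)$ at every step. Then every member of $\mathcal H$ lies in $W$. ∎

## 5. Pools of blocks

We work in a labelled model. A *label* is a pair $(h,g)$, where $h$ is an edge of $F$ and $g:h\to[n]$ is any map. Let $X$ be the set of labels, so $|X|\le n^{r+1}$. Let
$$W\sim X_p,\qquad p=\lambda n^{-\alpha}.$$
A map $\varphi:U\to[n]$, with $U\subseteq V$, is *realized* if $(h,\varphi|_h)\in W$ for every edge $h\subseteq U$.

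The sets $g(h)$, taken over $(h,g)\in W$ with $g$ injective, form a hypergraph distributed as $G^r(n,p')$ for some $p'\le r!\,e(V)\,p$. Each realized injection $V\to[n]$ gives a copy of $F$ in it. It therefore suffices to prove Theorem 1(a) in the labelled model.

Let $W_0$ be the part of $W$ whose labels belong to non-crossing edges.

**Lemma 6.** *There are constants $K,\lambda_0\ge1$, depending only on $F$, such that the following holds whp if $\lambda_0\le\lambda\le\log^2n$. For each $1\le i\le k$ there is a nonempty family $\mathcal P_i$ of realized injections $B_i\to[n]$, determined by $W_0$, such that a uniformly random $\varphi\in\mathcal P_i$ satisfies:*

*(P1) $\mathbb P(\varphi(B_i)\subseteq I)\ge1/K$ for every $I\subseteq[n]$ with $|I|\ge n/v$;*

*(P2) $\mathbb P(\varphi|_Y=g)\le Kn^{-1}\lambda^{-e(\overline Y)}$ for every nonempty $Y\subseteq B_i$ and every $g:Y\to[n]$.*

*Proof.* Write $B=B_i$. If $|B|=1$, take all $n$ maps. Otherwise let $\mathcal Q$ be the set of all realized injections $B\to[n]$. Put
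$$\Phi=n^{|B|}p^{e(B)}=n\lambda^{e(B)}\ge n.$$
Since $B$ is tight, every nonempty $U\subseteq B$ satisfies
$$n^{|B|-|U|}p^{e(B)-e(U)}=n^{-f(U)}\lambda^{e(B)-e(U)}.\tag{3}$$
Given that $\varphi$ is realized, (3) bounds the expected number of members of $\mathcal Q$ that agree with $\varphi$ exactly on $U$.

*Every large set contains many copies.* Fix $I$ with $|I|\ge n/v$. The number of members of $\mathcal Q$ with image in $I$ has mean $\mu\ge2c_1\Phi$, for some $c_1=c_1(F)>0$. Two maps that share a label agree on a set $U$ with $e(U)\ge1$. So by (3), the sum in Janson's inequality satisfies $\Delta\le2^v\mu\lambda^{e(B)-1}$.

The count is therefore below $c_1\Phi$ with probability at most $\exp(-c_1n\lambda/2^{v+2})$. This is at most $4^{-n}$ if $\lambda_0$ is large. Hence whp every such $I$ contains the images of at least $c_1\Phi$ members of $\mathcal Q$.

*Few pairs agree.* For nonempty $Y\subseteq B$, put $D_Y=\lambda^{e(B)-e(\overline Y)}\ge1$. Let $Z_Y$ count the ordered pairs of members of $\mathcal Q$ that agree on $Y$, equal pairs included. Thus $Z_B=|\mathcal Q|$.

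Let $Y\subseteq U\subseteq B$. If $U$ is tight, it contains $\overline Y$, so (3) is at most $D_Y$. If $U$ is not tight, (3) is $o(1)$. Hence $\mathbb EZ_Y\le2^v\Phi D_Y$.

The variance of $Z_Y$ is at most the expected number of realized quadruples consisting of two such pairs that share a label. Each such quadruple can be ordered so that every map after the first agrees with an earlier map at some vertex. The first map contributes a factor at most $\Phi$ to the expectation. For a later map, let $U\neq\emptyset$ be the set of vertices at which it agrees with some earlier map. There are $O(n^{|B|-|U|})$ choices for it, and it has at least $e(B)-e(U)$ new labels. By (3),
$$\operatorname{Var}Z_Y=O(n\lambda^{4e(B)})=o(n^2).$$
By Chebyshev's inequality, whp $Z_Y\le C_1\Phi D_Y$ for all $Y$, where $C_1=2^v+1$.

*Trimming.* Put $C_2=2^{v+1}C_1/c_1$. Delete $\varphi\in\mathcal Q$ if, for some nonempty $Y$, more than $C_2D_Y$ members of $\mathcal Q$ agree with $\varphi$ on $Y$. This deletes at most $\sum_YZ_Y/(C_2D_Y)\le c_1\Phi/2$ maps. Let $\mathcal P_i$ consist of the rest.

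Then $|\mathcal P_i|\le C_1\Phi$, and every $I$ as above contains the images of at least $c_1\Phi/2$ members of $\mathcal P_i$. This gives (P1). The probability in (P2) is at most
$$\frac{C_2D_Y}{c_1\Phi/2}=\frac{2C_2}{c_1}\,n^{-1}\lambda^{-e(\overline Y)}.\qquad∎$$

## 6. Proof of Theorem 1(a)

Take $K,\lambda_0$ from Lemma 6 and $\varepsilon$ from Section 2. Let $\gamma$ be the least of the constants given by Lemma 5 for $\kappa=r+1$ and $1\le\ell\le e(V)$. Set
$$K_1=2^{v+8}K^v,\qquad C_0=\max\{\lambda_0,\ 2K^vK_1/\gamma\},$$
$$\lambda=C_0t^{1/s},\qquad L=K_1t,\qquad N=n/v.$$
We prove the result in the labelled model with $p=\lambda n^{-\alpha}$. By monotonicity, this gives Theorem 1(a) with $C=r!\,e(V)\,C_0$.

Condition on an outcome of $W_0$ for which the pools $\mathcal P_i$ of Lemma 6 exist. All estimates below are uniform over such outcomes.

Let $\Omega$ be the set of maps $\varphi:V\to[n]$, not necessarily injective, with $\varphi|_{B_i}\in\mathcal P_i$ for all $i\ge1$. Then $|\Omega|=nD$, where $D=\prod_{i=1}^k|\mathcal P_i|$. By (P2), $D\ge n/K$.

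### Step 1: a spread measure

We construct a random set of $N$ injective members of $\Omega$ whose images partition $[n]$.

For each of $N$ indices in turn, and for each $i=1,\dots,k$, choose a uniformly random member of $\mathcal P_i$ that avoids all vertices used so far. At least $n-N(v-1)=n/v$ vertices are always unused. So by (P1), there are always at least $|\mathcal P_i|/K$ options. At the end, assign the $N$ unused vertices to the $N$ indices by a uniformly random bijection. They serve as the images of $x$.

Fix $j\le N$ distinct members of $\Omega$. They can be assigned to indices in $(N)_j=N(N-1)\cdots(N-j+1)$ ways. Each assignment occurs with probability at most $(K^k/D)^j/(N)_j$. Hence the law of the random set is $q$-spread, with
$$q=K^v/D=O(1/n).$$

### Step 2: random candidates

Independently give each $u\in[n]$ a $\operatorname{Poisson}(L)$ number of *slots*. For each slot $\sigma$ and each $1\le j\le m$, independently generate:

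- a number $J_{\sigma,j}\sim\operatorname{Poisson}(1)$;
- an infinite sequence of independent *$j$-trials*, where a $j$-trial chooses independent uniform members of the pools of the blocks in $T_j\setminus T_{j-1}$.

For a slot $\sigma$ at $u$, define $\varphi_\sigma\in\Omega$ by setting $\varphi_\sigma(x)=u$ and using the first $j$-trial on $T_j\setminus T_{j-1}$ for each $j$. The multiplicities of the members of $\Omega$ among the maps $\varphi_\sigma$ are independent $\operatorname{Poisson}(L/D)$ variables.

Call $\sigma$ *alive* if $J_{\sigma,j}\ge1$ for all $j$. This has probability at least $2^{-v}$ and is independent of $\varphi_\sigma$. Put $\tau=\lceil3t\rceil\le4t$. Since $L/D=o(1)$, each member of $\Omega$ is the map of an alive slot, independently, with probability at least
$$2^{-v-1}L/D\ge17q\tau.$$
By Step 1 and Lemma 4, whp there are at least $(1-2^{-\tau})N$ alive slots whose maps are injective and have disjoint images.

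Call a vertex *heavy* if it has more than $2L$ slots. This has probability at most $\exp(-L/3)\le\exp(-2t)/(4v)$, independently for different vertices. By Chebyshev's inequality, with probability at least $1-4v/n$ there are at most $n\exp(-t)/(2v)$ heavy vertices.

Let $\Sigma$ be the set of slots at non-heavy vertices. Each heavy vertex is the image of $x$ in at most one of our disjoint maps. So whp the alive slots in $\Sigma$ supply disjoint injections that miss at most
$$2^{-\tau}n+\tfrac12n\exp(-t)\le n\exp(-t)$$
vertices.

It remains to couple the slots with $W\setminus W_0$ so that whp **the map of every alive slot in $\Sigma$ is realized.**

### Step 3: regularity of the slots

Let $\mathcal R_j$ be the event that the following hold for all $u,u'\in[n]$.

- (R1) For each $y\in T_j$, at most $\log^2n$ slots have $\varphi_\sigma(y)=u$.
- (R2) For all $y,y'\in T_j$ in different blocks, at most two slots have $\varphi_\sigma(y)=u$ and $\varphi_\sigma(y')=u'$.

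These counts are Poisson. By (P2), their means are at most $KL=O(\log n)$ and $K^2L/n$ respectively. Thus each condition in (R1) fails with probability $n^{-\omega(1)}$, and each condition in (R2) fails with probability $O(n^{-3}\log^3n)$. A union bound shows that whp all the events $\mathcal R_j$ hold.

### Step 4: realizing the layers

Let $X^{(j)}$ be the set of labels belonging to edges of $E_j$. After generating the numbers of slots, we proceed in stages $j=1,\dots,m$. Stage $j$ generates the numbers $J_{\sigma,j}$, the $j$-trials, and a set $W_j\subseteq X^{(j)}$. We arrange that, conditionally on everything before stage $j$:

1. the numbers and trials have the law prescribed in Step 2;
2. $W_j\sim X^{(j)}_p$;
3. if $\mathcal R_{j-1}$ holds, then with probability $1-O(1/n)$ we have $(h,\varphi_\sigma|_h)\in W_j$ for all $h\in E_j$ and all $\sigma\in\Sigma$ with $J_{\sigma,j}\ge1$.

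This will finish the proof. Property 1 preserves Steps 2 and 3. Property 2 shows that $W_0\cup W_1\cup\dots\cup W_m$ has the law of $W$. Property 3 realizes the crossing edges of all alive slots in $\Sigma$, and their other edges are realized by the definition of the pools.

Condition on everything before stage $j$. This determines $\Sigma$, the maps $\varphi_\sigma|_{T_{j-1}}$, and whether $\mathcal R_{j-1}$ holds. Generate the numbers and trials as in Step 2. If $E_j=\emptyset$ or $\mathcal R_{j-1}$ fails, generate $W_j$ independently. Otherwise let $\ell=|E_j|$.

A $j$-trial of $\sigma$ extends $\varphi_\sigma|_{T_{j-1}}$ to a map $\psi:T_j\to[n]$. Its *label set* is the $\ell$-set $\{(h,\psi|_h):h\in E_j\}$. Let $\mathcal H$ be the family of label sets of the first $J_{\sigma,j}$ of the $j$-trials of $\sigma$, over all $\sigma\in\Sigma$. For a nonempty set $A$ of labels, put
$$\eta(A)=\sum_{\sigma\in\Sigma}\mathbb P(\text{the label set of a }j\text{-trial of }\sigma\text{ contains }A).$$
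By Poisson splitting, $\mathcal H$ contains each $\ell$-set $A$ independently, with probability $w(A)=1-\exp(-\eta(A))\le\eta(A)$. For a smaller set $A$, the value $\eta(A)$ is the sum of $\eta$ over the $\ell$-sets containing $A$. So the hypotheses of Lemma 5 follow from
$$\frac{\eta(A)}{p^{|A|}}\le\begin{cases}n^{-\varepsilon}&\text{if }0<|A|<\ell,\\ \gamma&\text{if }|A|=\ell.\end{cases}\tag{4}$$

To prove (4), we may assume $\eta(A)>0$. Then $A=\{(h,g|_h):h\in S\}$ for some $S\subseteq E_j$ with $|S|=|A|$ and some map $g:\bigcup S\to[n]$. Let $a,b,Y_1,\dots,Y_b$ be as in Lemma 3. Let $\nu$ be the number of slots in $\Sigma$ whose maps agree with $g$ on $T_{j-1}\cap\bigcup S$.

A trial chooses the new blocks independently. So (P2) gives
$$\frac{\eta(A)}{p^{|A|}}\le K^v\,\nu\;n^{\alpha|S|-b}\;\lambda^{-|S|-\sum_ie(\overline{Y_i})}.\tag{5}$$
There are four cases.

- **$a=0$.** Here $\nu\le|\Sigma|\le2Ln$. By Lemma 3(i), (5) is at most $2K^vLn^{-2\varepsilon}\le n^{-\varepsilon}$.
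- **$a\ge1$ and $\alpha|S|<b$.** By (R1), $\nu\le\log^2n$. So (5) is at most $K^vn^{-2\varepsilon}\log^2n\le n^{-\varepsilon}$.
- **$a\ge2$ and $\alpha|S|=b$.** By Lemma 3(ii), $|A|=\ell$. By (R2), $\nu\le2$. So (5) is at most $2K^v/\lambda\le\gamma$.
- **$a=1$ and $\alpha|S|=b$.** Again $|A|=\ell$. By Lemma 3(iii), the old block is $\{x\}$, so $\nu\le2L$. The same lemma shows that $s<\infty$ and that (5) is at most
$$2K^vL\lambda^{-s}=2K^vK_1C_0^{-s}\le\gamma.$$

Since $n^{-\varepsilon}\le\gamma$ for large $n$, this proves (4).

Now sample $W_j$ from its conditional law given $\mathcal H$ in the coupling of Lemma 5. Property 2 holds by construction. If $\sigma\in\Sigma$ and $J_{\sigma,j}\ge1$, then the label set of the first $j$-trial of $\sigma$ belongs to $\mathcal H$. This gives property 3 and completes the proof of Theorem 1(a). ∎

## 7. Proof of Theorem 1(b)

The two obstructions are those identified in [JKV]. We give the details because we need them for all $t$ and $r$.

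Work in $G^r(n,p)$ with $p=\lambda n^{-\alpha}$. Set $c_0=1/(12v)$ and $c=c_0/(8v)$, and suppose $\lambda\le ct^{1/s}$. The estimates in both cases below are uniform in $\lambda$ and $t$.

**Case 1: $\lambda\le c_0$.** Fix a tight set $U$ with $|U|\ge2$. A tiling that misses at most $n\exp(-t)\le n/2$ vertices contains $j=\lceil n/(2v)\rceil$ vertex-disjoint copies of $F[U]$. The expected number of such collections is at most
$$\frac{(n\lambda^{e(U)})^j}{j!}\le(6v\lambda)^j\le2^{-j}=o(1).$$

**Case 2: $\lambda>c_0$.** Since $c<c_0$, this forces $s<\infty$. For each $y\in V$, fix a tight set $U_y\ni y$ with $e(U_y)=s_y$. For $u\in[n]$, let $\mathcal A_u$ be the family of edge sets of potential copies of $F[U_y]$ in which $u$ plays the role of $y$, over all $y\in V$.

Call $u$ *bare* if no member of $\mathcal A_u$ is present. A bare vertex lies in no copy of $F$. We have
$$\sum_{A\in\mathcal A_u}p^{|A|}\le\sum_y\lambda^{s_y}\le v(\lambda/c_0)^s\le t/8.$$
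By Harris's inequality, $u$ is bare with probability at least $\prod_{A\in\mathcal A_u}(1-p^{|A|})\ge\exp(-t/4)$. So the number $Z$ of bare vertices satisfies
$$\mathbb EZ\ge n\exp(-t/4)\ge n^{3/4}.$$

Suppose that neither $u$ nor $u'$ is bare. Then either these two increasing events occur disjointly, or some intersecting $A\in\mathcal A_u$ and $A'\in\mathcal A_{u'}$ are both present. The BK inequality therefore gives
$$\operatorname{Var}Z\le\sum_{u,u'}\ \sum_{\substack{A\in\mathcal A_u,\ A'\in\mathcal A_{u'}\\A\cap A'\ne\emptyset}}p^{|A\cup A'|}.$$

To bound this sum, fix the roles $y,y'$. The choices of the first copy have total weight at most $n\lambda^{s_y}=O(n\log n)$. Let $U\ne\emptyset$ be the set of vertices of $U_{y'}$ that the second copy maps into the first. Given $U$, the choices of the second copy contribute a factor
$$O\big(n^{|U_{y'}|-|U|}p^{s_{y'}-e(U)}\big)=O\big(n^{-f(U)}\lambda^{s_{y'}-e(U)}\big)=O(\log n).$$
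Hence $\operatorname{Var}Z=O(n\log^2n)=o((\mathbb EZ)^2)$. So whp $Z>\exp(-3/4)\,\mathbb EZ\ge n\exp(-t)$. ∎

**Remark.** Conjecture 1.1 of [JKV] is phrased as the equality of two thresholds. One is the factor threshold. The other is the threshold for a necessary condition: every vertex lies in a copy of $F$, and each vertex of $F$ has at least $n/v$ possible images under embeddings of $F$.

Our proof gives this form too. The condition holds whenever there is a factor. Conversely, let $p=o(n^{-1/d}(\log n)^{1/s})$. If $s<\infty$, Case 2 and monotonicity show that whp some vertex lies in no copy of $F$. If $s=\infty$, take a tight $U$ with $|U|\ge2$. The expected number of embeddings of $F[U]$ is $o(n)$, so whp each vertex of $U$ has fewer than $n/v$ possible images.
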